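# Slice genus bounds that are sharp on a fixed knot, and the halting problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Slice-torus invariants, such as the $\mathfrak{sl}_N$-concordance invariants, are the additive slice genus bounds that are sharp on torus knots. We construct a knot $K$ such that the bounds sharp on $K$ include all slice-torus invariants, but cannot be exhausted by any computable family. The reason is that the eventual effect of a summand $L$ on the smooth slice genus of the multiples of $K$ cannot be computed from $L$, even up to a bounded error.

## 1. Introduction

Many of the best lower bounds for the smooth slice genus $g_4$ are homomorphisms on the concordance group $\mathcal C$. Lewark [Le] showed that the Khovanov-Rozansky invariants $s_N$ supply several different ones, and that the Rasmussen invariant is not always the strongest. One may hope to keep adding computable homomorphisms until the best additive bound is reached. This paper finds an obstacle to that programme among the bounds that are sharp on one particular knot. We write connected sums additively.

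**Theorem 1.** *There are a knot $K$, a constant $C$, an undecidable set $H$ of positive integers and a computable sequence $L_1,L_2,\dots$ of algebraically slice knots with the following property. For all $i,j\ge1$ and all sufficiently large $n$:*

1. *if $i\in H$, then $|g_4(nK+jL_i)-g_4(nK)|\le C$;*
2. *if $i\notin H$, then $g_4(nK+jL_i)-g_4(nK)\ge j/16-C$.*

*In particular, no algorithm computes the integer $\liminf_n\,(g_4(nK+L)-g_4(nK))$ from a diagram of $L$, not even up to a bounded error.*

To translate this into a statement about homomorphisms, let $\hat g(K)=\lim g_4(nK)/n$ be the stable slice genus, a seminorm on $\mathcal C\otimes\mathbb R$ [Li2]. Recall that a homomorphism $\nu\colon\mathcal C\to\mathbb R$ with $\nu\le2g_4$ is *slice-torus* if equality holds on positive torus knots [Li1, Le]. We replace the torus knots by a single knot.

**Definition.** A *slice-$K$ invariant* is a homomorphism $\nu\colon\mathcal C\to\mathbb R$ with $\nu\le 2g_4$ and $\nu(K)=2\hat g(K)$.

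In the next two theorems, $K$, $H$ and the $L_i$ are those of Theorem 1. The signature $\sigma$ is normalised to be positive on positive knots.

**Theorem 2.** *The signature and all slice-torus invariants are slice-$K$ invariants. The largest value of a slice-$K$ invariant on $L_i$ is $0$ if $i\in H$, and at least $1/8$ otherwise. Hence the largest value of a slice-$K$ invariant on a given knot cannot be computed up to a bounded error.*

Call a family $(\nu_k)$ *computable* if an algorithm approximates $\nu_k(L)$ to any requested precision, given $k$ and a diagram of $L$. An example is $\sigma,2\tau,s_2,s_3,\dots$

**Theorem 3.** *There is a slice-$K$ invariant that is at least $1/8$ on infinitely many of the $L_i$. But for every computable family of slice-$K$ invariants, only finitely many $L_i$ receive a positive value from some member of the family.*

So some slice-$K$ invariant obstructs infinitely many of these knots in a way that no computable slice-$K$ invariant can imitate.

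The knot $K$ is built for the purpose. We do not prove that $g_4$ or $\hat g$ is itself uncomputable. Our lower bounds come from signatures, which are not sharp on large torus knots, so we also leave open the following.

**Question.** Can the largest value of a slice-torus invariant on a given knot be computed?

The closest earlier work is that of Feller, Lewark and Lobb [FLL], who express this largest slice-torus value as a limit of differences of stable genera. Lemma 6.1 is the analogue of their formula. Casson-Gordon signatures were applied to the stable genus by Livingston [Li2] and Iltgen [Il], using Gilmer's theorem [Gi]. The device of cancelling a knot tied into one summand against its mirror image in another appears in [Li2]. Tilings have been related to a different seminorm, of Thurston type, in [CGG].

Our proof assigns a knot to each Wang tile. A connected sum of such knots has slice genus close to half its signature when the tiles fit together. Every defect that they are forced to make costs a definite amount of genus. The multiples of $K$ provide an unlimited stock of tiles for a Turing machine, and $L_i$ provides its input.

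Section 2 prepares the signatures, and section 3 defines the knots. Upper and lower bounds for their slice genus occupy sections 4 and 5. Section 6 treats slice-torus invariants, and section 7 proves the three theorems.

## 2. The Casson-Gordon signatures

Fix the prime $p=53$, and a transcendental unit complex number $\omega$ close to $\sqrt{-1}$. How close is specified in section 3.

A unitary representation $\alpha$ of the fundamental group of a closed oriented 3-manifold $M$ has an invariant $\rho(M,\alpha)$. If $(M,\alpha)$ bounds $(W,\alpha)$, then
$$\rho(M,\alpha)=\operatorname{sign}_\alpha W-\dim\alpha\cdot\operatorname{sign}W$$
by [APS, Theorem 2.4]. Let $M_X$ be the zero-surgery on a knot $X$, with meridian $\mu$. We fix signs so that the representation $\mu\mapsto z$ gives the Tristram-Levine signature $\sigma_X(z)$ whenever $\Delta_X(z)\ne0$.

Let $\Sigma_X$ be the double branched cover. The knot group modulo $\mu^2$ is $\pi_1(\Sigma_X)\rtimes\mathbb Z/2$, and the involution acts by $-1$ on $H_1(\Sigma_X)$. So a character $\chi\colon H_1(\Sigma_X)\to\mathbb Q/\mathbb Z$ defines a dihedral representation
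$$\mu\mapsto\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \pi_1(\Sigma_X)\ni\gamma\mapsto\operatorname{diag}\bigl(e^{2\pi i\chi(\gamma)},e^{-2\pi i\chi(\gamma)}\bigr).$$
Let $\alpha_\chi$ be its tensor product with the abelian representation $\mu\mapsto\omega$. It is metabelian, so it kills the longitude. Set
$$\sigma(X,\chi)=\rho(M_X,\alpha_\chi).$$
Note that $\sigma(X,0)=\sigma_X(\omega)+\sigma_X(-\omega)$. We identify $\mathbb F_p$ with $\frac1p\mathbb Z/\mathbb Z$.

The next proposition is the argument of [CG] and [Gi], carried out at $\omega$ rather than near $1$. This choice will allow the bound to be sharp at $\chi=0$.

**Proposition 2.1.** *Suppose that the $p$-primary part of $H_1(\Sigma_X)$ is $(\mathbb Z/p)^d$, and let $g=g_4(X)$. Then there is a subspace $U\subset\operatorname{Hom}(H_1(\Sigma_X),\mathbb F_p)$ with $\dim U\ge d/2-g$, such that $|\sigma(X,\chi)|\le4g$ for all $\chi\in U$.*

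*Proof.* Let $F\subset B^4$ be a surface of genus $g$ bounded by $X$, and let $Y$ be its double branched cover. Then $H_1(Y)$ is finite and $b_2(Y)=2g$. Let $U$ consist of the restrictions to $\Sigma_X$ of the characters of $H_1(Y)$ of $p$-power order.

Localise at $p$. The torsion subgroup of $H^2(Y)$ maps onto $U\subset H^2(\Sigma_X)$, so the image of $H^2(Y)$ has dimension at most $\dim U+2g$. This image is Poincaré dual to the kernel of $H_1(\Sigma_X)\to H_1(Y)$, which has dimension $d-\dim U$. This gives the bound on $\dim U$.

For $\chi\in U$, the representation $\alpha_\chi$ extends to a representation $\alpha$ of the same form over the exterior $W_0$ of $F$. Trivialise the normal circle bundle as $F\times S^1$ so that curves in $F\times\mathrm{pt}$ are null-homologous in $W_0$. Their images under $\alpha$ are rotations of odd order that commute with $\alpha(\mu)$, and so are trivial. Let $G$ be a handlebody with $\partial G=F\cup D^2$. Then $\alpha$ extends over $W=W_0\cup(G\times S^1)$, and $\partial W=M_X$.

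By the Mayer-Vietoris sequence, $H_2(W;\mathbb Q)$ has dimension $2g$, and $H_2(G\times S^1;\mathbb Q)$ injects as an isotropic subspace of dimension $g$. The intersection form is non-singular because $H_1(M_X)\cong H_1(W)$. Thus $\operatorname{sign}W=0$.

Since $\alpha(\mu)$ has no eigenvalue $1$, we have $H_*(W;\alpha)=H_*(W_0,\mu;\alpha)$. The latter chain complex is defined over the Laurent polynomial ring $\mathbb Z[\xi][\omega^{\pm1}]$, where $\xi$ is a non-trivial root of unity of $p$-power order. Modulo $1-\xi$, the representation becomes the sum of the abelian representations $\mu\mapsto\pm\omega$. Each of these specialises to the trivial one. Ranks of matrices cannot increase under specialisation, so
$$\dim H_2(W;\alpha)\le2\dim H_2(W_0,\mu;\mathbb F_p)=4g.$$
The last equality is Alexander duality. Hence $|\sigma(X,\chi)|=|\operatorname{sign}_\alpha W|\le4g$. ∎

We also need the standard formulas for sums and satellites (compare [Lit]).

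**Lemma 2.2.**

1. *$\sigma(X_1+X_2,\chi_1\oplus\chi_2)=\sigma(X_1,\chi_1)+\sigma(X_2,\chi_2)$.*
2. *Let $\eta$ be the meridian of a band of a Seifert surface of $X$, and let $\chi$ have values in $\mathbb F_p$. Tying a knot $J$ into the band, with zero framing, adds $2\sigma_J(e^{2\pi i\chi(\tilde\eta)})$ to $\sigma(X,\chi)$. Here $\tilde\eta$ is a lift of $\eta$.*

*Proof.* In both cases, glue $M_1\times I$ and $M_2\times I$ along a solid torus. In (1), $M_k=M_{X_k}$ and the solid tori are neighbourhoods of meridians. In (2), $M_1=M_X$ and $M_2=M_J$, and they are neighbourhoods of $\eta$ and of the meridian of $J$. The result is a cobordism from $M_1\sqcup M_2$ to the zero-surgery on the new knot, and the representations extend over it.

The first homology of the solid torus injects into that of $M_2$, both with rational and with twisted coefficients. Indeed, in (1) the twisted homology of the solid torus vanishes, and in (2) the representation on $M_2$ is a sum of two characters. So all second homology of the cobordism comes from its boundary, and both its signatures vanish. ∎

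## 3. Tile knots

### Ports and weights

A *tile* is a unit square whose four sides carry colours from a fixed, effectively enumerated set. In a tiling, tiles are translated but not rotated, and touching sides have the same colour. A *marked tile* is a tile together with a parity $\epsilon\in(\mathbb Z/2)^2$.

The four sides and four corners of a marked tile are its *ports*. Their *kinds* are N, E, S, W and NE, NW, SE, SW. Placing the tile at $\epsilon+[0,1]^2$ gives each port a *location* in $\mathbb R^2/2\mathbb Z^2$. For a side, we use its midpoint.

Assign distinct powers of $p$, in a computable way, to all pairs of the following two forms:

- a location of a corner, together with one of the kinds NE, NW, SE;
- a location of a side, together with a colour.

Each port $e$ now receives a *weight* $a_e$. A corner of kind NE, NW or SE receives its assigned power. A corner of kind SW receives minus the sum of the three powers for its location. A side receives its assigned power if it is of kind N or E, and minus that power otherwise.

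A *complete set* of ports is either four corners of the same location and of different kinds, or two sides of the same location and colour and of opposite kinds. Its total weight is zero.

**Lemma 3.1.** *A collection of at most $25$ ports of total weight zero is a disjoint union of complete sets.*

*Proof.* The total weight has the form $\sum c_sp^s$ with $|c_s|\le25<p$. So all the $c_s$ vanish, which is the claim. ∎

### The underlying surface

View a tile as the floor of a cube. Identify its sides with the floor edges, and its corners with the vertical edges. In the boundary of the cube, draw a graph with one vertex in the floor, one vertex in each of the four walls, and one edge crossing each port. This graph is a wheel. Its spokes correspond to the sides, and its rim edges to the corners.

Thicken the graph within the boundary of the cube to five discs and eight bands, and push the result slightly inside. Insert half-twists into the bands as follows.

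| port | NE | SE | NW | SW | E | W | N | S |
|---|---|---|---|---|---|---|---|---|
| half-twists | $p$ | $p$ | $p$ | $-3p$ | $p$ | $-p$ | $0$ | $0$ |

Call this surface $F_0$. It is orientable: orient the floor disc and the north and south discs as the boundary of the cube, and the east and west discs in the opposite way.

The two untwisted bands join three of the discs into one. This exhibits $F_0$ as a boundary connected sum of two pretzel surfaces of genus one. Its boundary is the knot
$$R=P(p,p,p)+P(p,-p,-3p).$$
We choose the handedness so that the first summand is a positive knot.

For an odd pretzel knot $P(a,b,c)$, the symmetrised Seifert form has determinant $ab+bc+ca$. Its Tristram-Levine form at $\pm\sqrt{-1}$ has determinant $ab+bc+ca-1$. Here $ab+bc+ca$ equals $3p^2$ for the first summand and $-p^2$ for the second. So for $\omega$ close to $\sqrt{-1}$,
$$\sigma(R)=2,\qquad\sigma(R,0)=\sigma_R(\omega)+\sigma_R(-\omega)=4.$$

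The symmetrised Seifert matrix of $F_0$ is $p$ times a matrix of determinant $-3$. Hence the $p$-primary part of $H_1(\Sigma_R)$ is $(\mathbb Z/p)^4$, and
$$\operatorname{Hom}(H_1(\Sigma_R),\mathbb F_p)=\operatorname{Hom}(H_1(S^3\setminus F_0),\mathbb F_p)=H_1(F_0;\mathbb F_p).$$
In other words, characters are flows on the wheel. The value $x_e(\chi)$ of $\chi$ on the meridian of the band $e$ is the flow through that band. It follows that:

- the four corner functionals $x_e$ form a basis of the dual space;
- the functional of a side is, up to sign, the difference of the functionals of its two corners.

Choose $C_0$ such that $|\sigma(R,\chi)-4|\le C_0$ for all these characters.

### The knots

Let $\gamma$ generate $\mathbb F_p^\times$. Define $f\colon\mathbb F_p\to\mathbb Z$ by $f(\pm1)=1$, $f(\pm\gamma)=-1$, and $f=0$ elsewhere. The signatures at distinct points of the open upper half circle are linearly independent as functions on knots [CL, Theorem 1]. So there are a knot $J$ and an integer $N\ge3072(C_0+1)$ with
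$$2\sigma_J(e^{2\pi iu/p})=Nf(u)\qquad\text{for all }u\in\mathbb F_p.$$
After adding its reverse to $J$, and doubling $N$, we may assume that $J$ is reversible.

Let $D$ be the untwisted positive Whitehead double of the positive trefoil. It is reversible and has trivial Alexander polynomial. Let $m\ge0$ be an integer, to be fixed in section 7.

**Definition.** The *tile knot* of a marked tile is the boundary of the surface obtained from $F_0$ as follows. Tie $a_eJ$ into each band $e$. In addition, tie $mD$ into each of the bands NE, NW and SE, and $-3mD$ into the band SW.

Every tile knot has the Seifert form of $R$. Let $X$ be a sum of $n$ tile knots. Then $\sigma(X)=2n$, so $g_4(X)\ge n$. For a character $\chi=(\chi_1,\dots,\chi_n)$, Lemma 2.2 gives
$$\sigma(X,\chi)=\sum_{j=1}^n\sigma(R,\chi_j)+N\sum_e a_ef(x_e(\chi)),\tag{1}$$
where $e$ runs over all $8n$ ports.

## 4. From tilings to surfaces

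**Proposition 4.1.** *Consider a tiling of the torus $\mathbb Z/2u\times\mathbb Z/2v$, with each tile marked by its position modulo $2$. Let $n=4uv$. Then the sum of the $n$ tile knots has slice genus at most $n+1$.*

*Proof.* Draw the tiling on a standard torus in $S^3$. Erect a cube over each square, inside a collar of the torus. Put the corresponding tile knot, with its surface, in each cube. This gives a split link with $n$ components.

At each of the $2n$ walls, two discs face each other. Each is a hexagon, with three sides attached to bands and three free sides. Together they are the two ends of a thin prism. Perform saddle moves along the three rectangles of the prism that join free sides. The two discs are both oriented as the boundaries of their cubes, or both in the opposite way. So these saddles respect orientations.

The resulting link bounds a surface in $S^3$, obtained by deleting the two discs at each wall and inserting the other three rectangles of the prism. Thus every band is continued by the corresponding band in the next cube. This surface consists of

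- $n$ annuli, each made of the four corner bands around a vertical edge;
- the floor discs, joined by bands that are each made of two side bands.

Along every annulus and every joining band, the half-twists add up to zero. The knots tied in add up to a slice knot, because the ports involved form a complete set and $m+m+m-3m=0$.

Removing a slice knot from a band changes the boundary link by a concordance. After removing them all, we are left with small cylinders around the vertical edges, and a neighbourhood of the dual grid in the torus. Their boundary is an unlink with $2n+n$ components, which we cap off with discs.

We have constructed a connected oriented surface in $B^4$, bounded by the split link, of Euler characteristic $-6n+3n$. Its genus is therefore $n+1$.

Finally, regard this surface as lying in $S^4$ minus $n$ disjoint balls, with one tile knot on the boundary of each ball. Join the balls by $n-1$ disjoint arcs on the surface, in the pattern of a tree, and remove neighbourhoods of the arcs. What remains is a surface of the same genus in a 4-ball, bounded by the connected sum. ∎

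## 5. From surfaces to tilings

This section proves a quantitative converse.

**Proposition 5.1.** *Let $X$ be a sum of $n$ tile knots, indexed by a set of* sites*, and let $g_4(X)=n+\delta$. Then there are partially defined injective maps $\mathsf e,\mathsf n$ from sites to sites, and a set of* good *sites, with the following properties.*

1. *At most $64\delta$ sites are not good.*
2. *If $j$ is good, then $\mathsf ej$ and $\mathsf nj$ are defined. The east colour of $j$ is the west colour of $\mathsf ej$, and the north colour of $j$ is the south colour of $\mathsf nj$.*
3. *If $j$, $\mathsf ej$ and $\mathsf nj$ are good, then $\mathsf{ne}j=\mathsf{en}j$.*

We need a lemma of the kind used for systems of linear equations in [CGJKR].

**Lemma 5.2.** *Let $y_1,\dots,y_k$ be non-zero, pairwise non-proportional functionals on a finite $\mathbb F_p$-vector space, spanning a space of dimension $r$. Let $f_1,\dots,f_k\colon\mathbb F_p\to\mathbb R$ each have sum $0$ and maximum at least $1$. Then some vector $\chi$ satisfies*
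$$\sum_cf_c(y_c(\chi))\ge r^2/4k.$$

*Proof.* Choose a basis of the span from among the $y_c$. Select each basis element independently with probability $\theta=r/2k$. Every $y_c$ outside the basis involves at least two basis elements. So it lies in the span of the selection with probability at most $\theta^2$. Whenever this happens, discard one of the basis elements that it involves.

The expected number of remaining elements is at least $\theta r-\theta^2k=r^2/4k$. So there is an independent set of at least this size whose span contains no further $y_c$.

For each $y_c$ in this set, prescribe a value that maximises $f_c$. Choose $\chi$ uniformly subject to these conditions. Every other $y_c(\chi)$ is uniformly distributed, so its term has mean zero. ∎

*Proof of Proposition 5.1.* We have $\delta\ge0$. Proposition 2.1 provides a space $U$ of characters with
$$\dim U\ge n-\delta,\qquad \sigma(X,\chi)\le4n+4\delta\quad\text{for all }\chi\in U.$$
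Regard each $x_e$ as an element of $U^*$. The corner functionals span $U^*$.

*Step 1: blocks.* A *block* is a complete set of ports whose functionals agree up to sign. Fix a maximal family of disjoint blocks; from now on, "block" refers to a member of this family. Call a port *loose* if it lies in no block.

Let $b$ be the number of loose ports, and let $Z\subset U^*$ be the span of their functionals. Put
$$E=\delta+\dim Z.$$
Our aim is to show that $E\le4\delta$.

The functionals of the corner blocks span $U^*/Z$. Choose a set $\mathcal B$ of corner blocks whose functionals form a basis of $U^*/Z$. Then $|\mathcal B|\ge n-E$. So at most $4E$ corners lie outside the blocks of $\mathcal B$.

Call a side *regular* if both its corners lie in blocks of $\mathcal B$. At most $8E$ sides are irregular. The two corners of a regular side have different locations, so they lie in different blocks. The functional of the side is thus a signed sum of two distinct basis elements of $U^*/Z$. In particular, a regular side is not loose. Hence
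$$b\le4E+8E=12E.\tag{2}$$

*Step 2: classes of loose ports.* Divide the loose ports with $x_e\ne0$ into classes of proportional functionals. In each class $c$, choose one of the functionals as $y_c$, and write $x_e=\lambda_ey_c$. Define
$$f_c(u)=\sum_{e\in c}a_ef(\lambda_eu).$$
This function is integer-valued and has sum zero. Call the class *balanced* if $f_c=0$. Otherwise, $f_c$ has maximum at least $1$.

We claim that a balanced class has at least $26$ ports. For $\lambda\in\mathbb F_p^\times/\pm1$, let $A(\lambda)$ be the total weight of the ports of the class with $\lambda_e=\pm\lambda$. For $u\ne0$ we have
$$f_c(u)=A(u^{-1})-A(\gamma u^{-1}).$$
So for a balanced class, $A$ is constant on a group of order $26$. If the class has at most $25$ ports, this constant is zero. By Lemma 3.1, the ports with $x_e=\pm y_c$ then contain a complete set. This contradicts the maximality of our family of blocks, and proves the claim.

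Let $k\le b$ be the number of unbalanced classes, and let $r$ be the rank of their functionals. By the claim and (2),
$$\dim Z\le r+b/26\le r+E/2.\tag{3}$$

*Step 3: characters with small support.* Let $U_0\subset U$ be the common kernel of the functionals of $\mathcal B$. Restriction identifies $Z$ with $U_0^*$. So on $U_0$, the functionals of the unbalanced classes are still non-zero, pairwise non-proportional, and of rank $r$.

A character $\chi\in U_0$ is non-zero on at most $4E$ corners. Therefore $\chi_j=0$ for all but at most $4E$ sites, and the first sum in (1) is at least $4n-4C_0E$. In the second sum, each block contributes zero, since $f$ is even and the block has total weight zero. It follows that for all $\chi\in U_0$,
$$N\sum_cf_c(y_c(\chi))\le4\delta+4C_0E\le4(C_0+1)E.$$
If $k>0$, Lemma 5.2 and $k\le12E$ give
$$r^2\le\frac{192(C_0+1)}{N}E^2\le\frac{E^2}{16}.$$
So $r\le E/4$, which also holds if $k=0$. By (3) we get $E\le\delta+3E/4$, that is, $E\le4\delta$.

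*Step 4: the maps.* Consider a block made of two regular sides. Their functionals agree up to sign, so they involve the same two elements of $\mathcal B$. Comparing locations shows that their corners correspond in the expected order. For example, if the east side of $j$ is paired with the west side of $j'$, then the NE corner of $j$ shares a block with the NW corner of $j'$. Likewise, the SE corner of $j$ shares a block with the SW corner of $j'$.

In this situation set $\mathsf ej=j'$, and define $\mathsf n$ in the same way. Call $j$ good if both maps are defined at $j$. Every regular side lies in a block. So at most $16E\le64\delta$ sides are irregular or paired with an irregular side. This proves (1) and (2) of the proposition.

For (3), consider the block containing the NE corner of $j$. It contains the SW corner of $\mathsf{ne}j$ and the SW corner of $\mathsf{en}j$. A block has only one corner of each kind, so these sites coincide. ∎

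## 6. Slice-torus and slice-$K$ invariants

For any knot $K$ and any $L\in\mathcal C\otimes\mathbb R$, put
$$\ell_K(L)=\lim_{t\to\infty}\bigl(\hat g(tK+L)-t\,\hat g(K)\bigr).$$
The expression is non-increasing in $t$ and bounded below. The limit is subadditive and positively homogeneous in $L$.

**Lemma 6.1.** *The slice-$K$ invariants are precisely the linear functionals $\nu\le2\ell_K$. Their largest value on $L$ is $2\ell_K(L)$.*

*Proof.* We have $\ell_K\le\hat g$ and $\ell_K(\pm K)=\pm\hat g(K)$. So every linear $\nu\le2\ell_K$ is a slice-$K$ invariant. Conversely, a slice-$K$ invariant satisfies $\nu\le2\hat g$, and so
$$\nu(L)=\nu(tK+L)-t\nu(K)\le2\hat g(tK+L)-2t\,\hat g(K).$$
The last statement follows from the Hahn-Banach theorem. ∎

The copies of $D$ in the tile knots serve to control the slice-torus invariants. Tying in such knots to achieve quasi-positivity is an idea of Borodzik and Feller [BF], building on work of Rudolph.

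**Proposition 6.2.** *Given finitely many marked tiles, there is an $m$ such that every slice-torus invariant takes the value $2$ on each of their tile knots.*

*Proof.* Fix a marked tile. Let $F(m_1,m_2,m_3,m_4)$ be its surface with $m_1D,\dots,m_4D$ tied into the bands NE, NW, SE, SW, in addition to the multiples of $J$. The tile knot bounds $F(m,m,m,-3m)$.

Regard $F(0,0,0,0)$ as one disc with these four bands attached. Shrink the disc, make it tangent to the standard contact structure at its centre, and make the cores of the bands Legendrian. Along each core, the contact framing differs from the surface framing by an integer.

The knot $D$ has a Legendrian representative with Thurston-Bennequin number $1$ [Ru]. Summing a core with it raises the contact framing by $2$, and stabilising lowers it by $1$. So if all the $m_k$ are large, $F(m_1,\dots,m_4)$ is the ribbon of a Legendrian graph, and hence a quasi-positive surface [BI].

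Slice-torus invariants detect the genus of the boundary of such a surface, and they change by at most $-\chi$ along a connected cobordism [Le, section 5]. For large $m$, a slice-torus invariant $\nu$ thus takes the value $4$ on $\partial F(m,m,m,m)$. The same argument applied to mirror images gives the value $-4$ on $\partial F(-m,-m,-m,-3m)$.

Replacing one band takes two saddle moves. The tile knot differs from the first of these knots in one band, and from the second in three. So its value lies between $4-2$ and $-4+6$. ∎

## 7. Uncomputability

### The tiles

Let $H$ be a *simple* set [Po]. This means that $H$ is recursively enumerable, and that its complement is infinite but has no infinite recursively enumerable subset. In particular, $H$ is undecidable.

Choose a deterministic Turing machine, with a tape that is infinite to the right, which halts on the input $\ast^i$ if and only if $i\in H$. It starts on the first cell in the state $q_0$, and it never leaves the tape. It halts only in the state $q_h$, on the first cell, reading the empty symbol $\square$.

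We simulate the machine in the usual way (compare [Ro]). Tiles are written as (south, north, west, east). Below, $a$ and $b$ are tape symbols and $q,q'$ are states. The *machine tiles* are:

- $(a,a,o,o)$;
- $((q,a),b,o,\overrightarrow{q'})$ or $((q,a),b,\overleftarrow{q'},o)$, for each instruction that reads $a$ in state $q$, writes $b$, enters $q'$ and moves right or left, respectively;
- $(a,(q,a),\overrightarrow q,o)$ and $(a,(q,a),o,\overleftarrow q)$.

Suppose a row of machine tiles has the colour $o$ at both ends, and its south colours spell a configuration. Then its north colours spell the next configuration. Such a row exists whenever the machine makes a step within the given cells.

Call the colours that occur so far *inner*. All colours introduced from now on are new. Let $T$ be the finite set consisting of:

- the machine tiles;
- the *frame tiles* $(\mathsf l,\mathsf l,0,o)$, $(\mathsf r,\mathsf r,o,0)$, $(0,\square,\mathsf b,\mathsf b)$ and $(a,0,\mathsf t,\mathsf t)$;
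- the *caps*, which have an inner colour on one side and $0$ on the other three;
- the *blank tile* $(0,0,0,0)$.

For each $i\ge1$, let $S_i$ consist of:

- the *start tile* $(0,\mathsf l,0,c_{i,0})$;
- the tiles $(0,y_k,c_{i,k-1},c_{i,k})$ for $1\le k\le i$, where $c_{i,i}=\mathsf b$, $y_1=(q_0,\ast)$, and $y_k=\ast$ for $k>1$;
- the tiles $(0,\mathsf r,\mathsf b,0)$, $(\mathsf l,0,0,\mathsf t')$, $((q_h,\square),0,\mathsf t',\mathsf t)$ and $(\mathsf r,0,\mathsf t,0)$.

Fix $m$ by applying Proposition 6.2 to the tiles of $T$, with all four parities. For a tile $t$, let $[t]\in\mathcal C$ be the sum of its four tile knots. Extend this notation linearly to formal sums of tiles.

A *pattern* is a tiling of a torus $\mathbb Z/u\times\mathbb Z/v$ with $u$ and $v$ odd. We identify it with the formal sum $P$ of its tiles, and write $|P|=uv$. Repeat the pattern $2j$ times in one direction and twice in the other. Then each of its tiles occurs $j$ times with each parity. So Proposition 4.1 gives
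$$g_4(j[P])\le4j|P|+1\qquad(j\ge0).\tag{4}$$

For a tile $t$ that is not a cap, let $\bar t$ be the sum of $t$ and the caps that fit against its inner-coloured sides. The following are patterns, which we call *idle*:

- a machine tile with its four caps and four blanks, on a $3\times3$ torus;
- a frame tile with its cap and one blank, on a $3\times1$ or $1\times3$ torus;
- two caps that fit together, with one blank, on a $3\times1$ or $1\times3$ torus;
- a single blank.

Let $P_1,\dots,P_h$ be all the idle patterns, and put $n_0=4\sum|P_k|$. Let $\beta$ be the blank tile. Define
$$K=\sum_{k=1}^h[P_k],\qquad L_i=[\Lambda_i],\qquad \Lambda_i=\sum_{t\in S_i}\bar t-z_i\beta,$$
where $z_i$ is chosen so that the coefficients of $\Lambda_i$ add up to zero.

Diagrams of the $L_i$ are computable from $i$. All tile knots have the same Seifert form, so the $L_i$ are algebraically slice. By the signature bound and (4),
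$$nn_0\le g_4(nK)\le nn_0+h.\tag{5}$$
In particular, $\hat g(K)=n_0$.

### The two cases

**Lemma 7.1.** *Let $i\in H$. Then there is an $n_1$ such that for all $j\ge1$ and $n\ge jn_1$,*
$$nn_0\le g_4(nK+jL_i)\le nn_0+h+1.$$

*Proof.* Draw the halting computation as a rectangle. Its bottom row contains the input, followed by enough empty cells. Its left and right columns are frames, and its top row lies above the halting configuration. All its outer colours are $0$, so adding blanks turns it into a pattern $P$. This pattern contains each tile of $S_i$ once, and otherwise only machine tiles, frame tiles and blanks.

Calculate in the free abelian group on tiles, modulo the idle patterns. Then $\beta\equiv0$, and $\bar t\equiv0$ for every machine or frame tile $t$. Moreover, two caps that fit together add up to $0$. Each inner-coloured edge of $P$ contributes such a pair of caps to $\sum_{t\in P}\bar t$. Hence
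$$P\equiv\sum_{t\in P}\bar t\equiv\sum_{t\in S_i}\bar t\equiv\Lambda_i.$$
So $\Lambda_i=P+\sum d_kP_k$ for some integers $d_k$, and
$$nK+jL_i=j[P]+\sum_k(n+jd_k)[P_k].$$
Put $n_1=\max|d_k|$. For $n\ge jn_1$, all coefficients are non-negative, and the right-hand side is a sum of $nn_0$ tile knots. Now apply (4) and the signature bound. ∎

**Lemma 7.2.** *Let $L=\sum j_iL_i$ be a finite sum, with integers $j_i\ge0$ and all $i\notin H$. If $n\ge\sum j_iz_i$, then*
$$g_4(nK+L)\ge nn_0+\tfrac1{16}\sum j_i.$$

*Proof.* In $\mathcal C$, the knot $nK+L$ is a sum of $nn_0$ tile knots. Among its sites, $4\sum j_i$ carry start tiles. Apply Proposition 5.1. It suffices to assign injectively, to each of these sites, a site that is not good.

Begin at a site with a start tile, belonging to $S_i$. We construct rows of sites, and stop as soon as we meet a site that is not good.

For the first row, apply $\mathsf e$ repeatedly. The colours force the input tiles of $S_i$, then copies of $(0,\square,\mathsf b,\mathsf b)$, and finally $(0,\mathsf r,\mathsf b,0)$. No site can be repeated, since $\mathsf e$ is injective and only the first site has west colour $0$. So the row is finite. Its north colours spell $\mathsf l$, then the initial configuration on finitely many cells, then $\mathsf r$.

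Obtain each further row by applying $\mathsf n$ to the previous one. If its sites are all good, then by Proposition 5.1(3) consecutive sites are again related by $\mathsf e$. So their colours match. The first tile of the row has south colour $\mathsf l$, which leaves two possibilities.

- It is $(\mathsf l,0,0,\mathsf t')$. Then the next tile has south colour $(q_h,\square)$, so the machine has halted. This is impossible, as $i\notin H$.
- It is $(\mathsf l,\mathsf l,0,o)$. Only machine tiles have inner colours on both their south and west sides. By induction along the row, it continues with machine tiles and ends with $(\mathsf r,\mathsf r,o,0)$. Its north colours therefore spell $\mathsf l$, the next configuration, and $\mathsf r$.

This cannot continue for ever. The sites of the first column are distinct, because $\mathsf n$ is injective and only the first of them has south colour $0$. So we meet a site that is not good.

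That site determines the site at which we began. Apply $\mathsf n^{-1}$ until the south colour is $0$, and then $\mathsf e^{-1}$ until the west colour is $0$. Hence the assignment is injective, and $64\delta\ge4\sum j_i$. ∎

### Proofs of the theorems

*Proof of Theorem 1.* Put $C=h+1$. Statement (1) follows from Lemma 7.1 and (5). Statement (2) follows from Lemma 7.2 and (5).

Suppose that an algorithm computed the limit inferior up to an error $C'$. Choose $j>32(C+C')$. Running the algorithm on $jL_i$ would then decide whether $i\in H$. ∎

*Proof of Theorem 2.* The knot $K$ is a sum of $n_0$ tile knots, all from tiles of $T$. By Proposition 6.2, every slice-torus invariant takes the value $2n_0=2\hat g(K)$ on it. So does the signature.

Apply Lemmas 7.1 and 7.2 to the multiples of $nK+L$, for large $n$. This gives
$$\ell_K(L_i)=0\quad(i\in H),\qquad \ell_K\Bigl(\sum_{i\notin H}j_iL_i\Bigr)\ge\frac1{16}\sum_{i\notin H}j_i.\tag{6}$$
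By Lemma 6.1, the largest values are as stated. On $jL_i$, the largest value is either $0$ or at least $j/8$. So computing it up to a bounded error would decide $H$. ∎

*Proof of Theorem 3.* By homogeneity and continuity, the inequality in (6) holds for all finitely supported families of real numbers $j_i\ge0$.

The Mazur-Orlicz theorem [MO] states the following. Let $q$ be a sublinear function on a real vector space, let $v_i$ be vectors, and let $b_i$ be real numbers. Suppose that $\sum j_ib_i\le q(\sum j_iv_i)$ for all finite non-negative combinations. Then there is a linear functional $\nu\le q$ with $\nu(v_i)\ge b_i$ for all $i$.

Apply this to $q=2\ell_K$. By Lemma 6.1, we obtain a slice-$K$ invariant with $\nu(L_i)\ge1/8$ for each of the infinitely many $i\notin H$.

Now let $(\nu_k)$ be a computable family of slice-$K$ invariants. The set of all $i$ such that $\nu_k(L_i)>0$ for some $k$ is recursively enumerable. By Theorem 2, it is disjoint from $H$. Since $H$ is simple, this set is finite. ∎
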